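\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pb}{{}^{p}b}
\newcommand{\pH}{{}^{p}\mathbf{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\LR}{\mathrm{LR}}
\newcommand{\oHom}{\overline{\mathrm{Hom}}{}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\HS}{HS}

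\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Twisted traces and $p$-cells]{Twisted traces on Hecke categories and the $p$-cells of Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the left, right, and two-sided $p$-cells of a finite Weyl group coincide with its Kazhdan--Lusztig cells if and only if $p$ is a good prime. For good $p$, the cell modules and the order on two-sided cells are also the same as in characteristic $0$, so every two-sided Kazhdan--Lusztig ideal is spanned by $p$-canonical basis elements. The main tool is a duality for the trace of the Hecke category twisted by its grading. As an application, we show that in good characteristic the moment map sends the singular support of any Bruhat-constructible simple perverse sheaf on a flag variety onto the closure of a special nilpotent orbit.
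\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite Weyl group, and let $\bH$ be its Hecke algebra, with Kazhdan--Lusztig basis $(b_w)_{w \in W}$. For each prime $p$, the indecomposable parity sheaves on the flag variety give a second basis $(\pb_w)_{w \in W}$, the \emph{$p$-canonical basis}~\cite{jw}. Each basis partitions $W$ into left, right, and two-sided cells. The cells of the second basis are called \emph{$p$-cells}. The purpose of this paper is to compare the two partitions.

The question comes from the study of tilting modules for reductive groups. Their characters are given by the $p$-canonical basis of the affine Weyl group~\cite{amrw}, and yet the Humphreys conjecture describes their support varieties by ordinary cells. Achar and Hardesty~\cite{ah1} identified the cohomology of tilting modules with silting objects on the nilpotent cone, and in~\cite{ah2} they showed that these objects are compatible with the stratification by orbits. Combinatorially, this says that the $p$-canonical basis respects the Kazhdan--Lusztig cell filtration on a certain quotient of the affine Hecke algebra. Behind these results lies a general question, discussed in~\cite[\S5.3]{ahr} and~\cite[\S1.3]{ar-icm}: when does the $p$-canonical basis respect Kazhdan--Lusztig cells?

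For finite Weyl groups, Jensen~\cite{jensen} proved that $p$-cells and Kazhdan--Lusztig cells agree in type $A$, and that Kazhdan--Lusztig cells are unions of $p$-cells in types $B$ and $C$ when $p>2$. He also found that the latter statement fails in type $C_3$ when $p = 2$. His arguments use star operations and the combinatorial classification of cells in these types. The cells at the two ends of the cell order are studied in~\cite{mrt}. In general, one cannot hope to proceed by computing the basis: the two bases differ for primes exponentially large in the rank~\cite{w-torsion}, and they can differ within a single cell module~\cite{lm}.

Our main result settles the question for all finite Weyl groups: \emph{the left, right, and two-sided $p$-cells of $W$ coincide with its Kazhdan--Lusztig cells if and only if $p$ is good for $W$} (Theorems~\ref{thm:two-sided}, \ref{thm:left}, and~\ref{thm:bad}). For good $p$, we show further that each left cell module is isomorphic over $\Z[v^{\pm1}]$ to its Kazhdan--Lusztig counterpart, and that the two orders on two-sided cells agree (Theorem~\ref{thm:order}). In particular,
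\[
\pb_w \in \sum_{y \le_\LR w} \Z[v^{\pm1}]\, b_y \qquad\text{for all $w \in W$.}
\]

The proof rests on the following construction. To an object $Y$ of the Hecke category we attach a right $\bH$-module $T_Y$, the trace of the functor $Y \star ({-})$ twisted by the grading. It is modeled on the cohomology of Deligne--Lusztig varieties, with an indeterminate in place of the size of the finite field. The module $T_Y$ is defined over the Witt vectors, so it can only grow under reduction modulo $p$. On the other hand, in every characteristic a duality argument embeds $T_Y$ in a sum of copies of the cell ideal generated by $Y$ (Proposition~\ref{prop:embed}). When $p$ is good, the Hecke algebra over $\overline{\mathbb{F}}_p(v)$ is semisimple, and these two facts force each $p$-cell ideal to be a Kazhdan--Lusztig ideal. For left cells we need in addition a Lefschetz formula for $T_Y$ (Proposition~\ref{prop:lefschetz}). Neither argument uses a classification of cells.

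As an application, in Section~\ref{sec:nilpotent} we extend to good characteristic the theorem of Barbasch--Vogan and Borho--Brylinski that attaches a special nilpotent orbit to a simple perverse sheaf on the flag variety. We do not settle the comparison of cells for affine Weyl groups. We do find, in every two-sided cell of such a group, an element whose $p$-cell ideal stays inside the Kazhdan--Lusztig ideal (Corollary~\ref{cor:affine}). This is a Hecke algebra counterpart, for all nilpotent orbits, of the construction in~\cite{ah1} of silting objects on Richardson orbit closures.

\subsection*{Contents}
Section~\ref{sec:traces} collects general facts on twisted traces. Section~\ref{sec:hecke} recalls the Hecke category and derives some consequences of positivity that hold for all $p$. Two-sided cells are treated in Section~\ref{sec:two-sided}, and left cells in Section~\ref{sec:left}. Section~\ref{sec:nilpotent} uses characteristic cycles to determine the two-sided order. Finally, Section~\ref{sec:bad} shows that every bad prime produces additional cells.

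\section{Background on twisted traces}
\label{sec:traces}

\subsection{Definition and first properties}

Let $E$ be a commutative ring. By a \emph{graded category} over $E$ we mean an $E$-linear additive Karoubian category $\sM$ with a shift functor $(1)$ and with a \emph{generator} $P$: every object is a summand of a finite sum of shifts of $P$. We write $\Hom^i(Z,Z') = \Hom(Z,Z'(i))$ and $\Hom^\bullet = \bigoplus_i \Hom^i$. All functors are $E$-linear and commute with the shift. The split Grothendieck group $K(\sM)$ is a $\Z[v^{\pm1}]$-module, with $v[Z] = [Z(1)]$.

Fix a commutative $E[v^{\pm1}]$-algebra $F$. When $E$ is a field, we always take $F = E(v)$.

\begin{defn}
The \emph{twisted trace} $\Tr(\sM,\Phi)$ of a functor $\Phi: \sM \to \sM$ is the quotient of $F \otimes_E \bigoplus_Z \Hom^\bullet(Z,\Phi Z)$ by the relations
\begin{equation}\label{eqn:cyclic}
[m \circ a] = v^{\deg a}\,[\Phi(a) \circ m]
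\end{equation}
for all homogeneous $a \in \Hom^\bullet(Z,Z')$ and $m \in \Hom^\bullet(Z',\Phi Z)$.
\end{defn}

This is the zeroth quantum Hochschild homology of~\cite{bpw}. A functor $\sM \to \sM'$ that intertwines $\Phi$ and $\Phi'$ induces a map $\Tr(\sM,\Phi) \to \Tr(\sM',\Phi')$. Relation~\eqref{eqn:cyclic} implies that
\begin{equation}\label{eqn:additive}
[m \oplus m'] = [m] + [m'], \qquad [m(1)] = v[m].
\end{equation}

\begin{lem}\label{lem:morita}
Let $\Phi: \sM \to \sM$ be a functor.
\begin{enumerate}
\item The module $\Tr(\sM,\Phi)$ is unchanged if only $Z = Z' = P$ is allowed in its definition.\label{it:generator}
\item If $\Phi$ takes values in a full graded subcategory $\sM'$, then $\Tr(\sM',\Phi) \to \Tr(\sM,\Phi)$ is an isomorphism.\label{it:image}
\end{enumerate}
\end{lem}
\begin{proof}
\eqref{it:generator}~For each $Z$, write $\id_Z = \sum a_j c_j$, where $c_j: Z \to P$ and $a_j: P \to Z$ are homogeneous of opposite degrees. The inverse of the obvious map is $[m] \mapsto \sum v^{\deg c_j}[\Phi(c_j) m a_j]$. To see that it respects~\eqref{eqn:cyclic}, insert the decomposition of $\id_{Z'}$ between $m$ and $a$.

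\eqref{it:image}~Applying~\eqref{eqn:cyclic} to $\id_{\Phi Z} \circ m$ gives $[m] = v^{\deg m}[\Phi(m)]$. The right-hand side makes sense in $\Tr(\sM',\Phi)$ and respects~\eqref{eqn:cyclic}, so it defines the inverse map.
\end{proof}

For the rest of this section, $E = \bk$ is an algebraically closed field, and each $\Hom^i(Z,Z')$ is finite-dimensional. An endomorphism $f$ of $Z$ of degree $0$ splits $Z$ into generalized eigenobjects $Z_\lambda$, and we set
\[
\ch(f) = \sum_{\lambda \in \bk} \lambda\, [Z_\lambda] \in F \otimes_{\Z[v^{\pm1}]} K(\sM).
\]
For $f$ homogeneous of nonzero degree, set $\ch(f) = 0$. The coefficient of an indecomposable object in $\sum \lambda [Z_\lambda]$ is the trace of $f$ on its multiplicity space. Thus $\ch$ is linear, and
\begin{equation}\label{eqn:ch-cyclic}
\ch(c \circ a) = v^{\deg a}\ch(a \circ c).
\end{equation}
It is clear from the definition that $\ch$ is compatible with functors.

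\subsection{Finite-dimensional algebras}

Assume now that $\End^\bullet(P)$ is finite-dimensional. Let $A = F \otimes \End^\bullet(P)$, and make $M = F \otimes \Hom^\bullet(P,\Phi P)$ into an $A$-bimodule by the rule $a \cdot m \cdot a' = v^{\deg a}\Phi(a) \circ m \circ a'$. Then $M$ is projective as a right module, its right dual is $F \otimes \Hom^\bullet(\Phi P,P)$, and Lemma~\ref{lem:morita} gives
\[
\Tr(\sM,\Phi) = M/[A,M].
\]
The next statement is a form of the nondegeneracy of the pairing on Hochschild homology~\cite{shklyarov, polishchuk}. We include a direct proof.

\begin{prop}\label{prop:nondeg}
Suppose that $\End^\bullet(P)$ has finite global dimension. For $m \in M$ and a right $A$-linear map $n: M \to A$, let $\langle m,n\rangle$ be the trace of the operator $u \mapsto n(u \cdot m)$ on $A$. If $\langle m,n\rangle = 0$ for all $n$, then $m \in [A,M]$.
\end{prop}
\begin{proof}
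Let $Q$ be a finitely generated projective left $A$-module, and write $\id_Q = \sum \xi_j({-})q_j$. A left $A$-linear map $g: Q \to M \otimes_A Q$ has a Hattori--Stallings trace
\[
\HS(g) = \sum_j [(1 \otimes \xi_j)(g(q_j))] \in M/[A,M].
\]
This is additive and cyclic. Hence, for chain maps of bounded complexes of such modules, the alternating sum of the traces is invariant under homotopies and homotopy equivalences.

Since $\bk$ is algebraically closed, our assumption gives a finite resolution $Q_\bullet \to A$ by finitely generated projective bimodules. It is a homotopy equivalence of complexes of left modules, and of right modules. So $Q_\bullet \otimes_A M$ and $M \otimes_A Q_\bullet$ are both resolutions of $M$. The first consists of projective bimodules, so $\id_M$ lifts to a chain map of bimodules $\gamma: Q_\bullet \otimes_A M \to M \otimes_A Q_\bullet$. The left $A$-linear chain map $g(q) = \gamma(q \otimes m)$ lifts the map $A \to M$, $a \mapsto a \cdot m$. Therefore
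\[
[m] = \sum_i (-1)^i \HS(g_i).
\]

We claim that each term vanishes. After extending $\gamma_i$ by zero to a free bimodule and taking diagonal entries, we may assume that $Q_i = A \otimes_F A$. Choose an $F$-basis $(m_j)$ of $M$. The bimodule map $\gamma_i: A \otimes_F M \to M \otimes_F A$ has the form $a \otimes x \mapsto \sum a m_j \otimes n_j(x)$, where the $n_j$ are right $A$-linear. Then $g_i(1 \otimes u) = \sum m_j \otimes n_j(u \cdot m)$, so $\HS(g_i) = \sum \langle m,n_j\rangle [m_j] = 0$.
\end{proof}

\begin{lem}\label{lem:projective}
Suppose that $\Hom^\bullet(P,\Phi P)$ is a projective bimodule over $\End^\bullet(P)$. Then $\dim_F \Tr(\sM,\Phi)$ is the trace of $\Phi$ on $K(\sM)/(v-1)$.
\end{lem}
\begin{proof}
The bimodule is a sum of bimodules $\Lambda e \otimes e'\Lambda$, where $\Lambda = \End^\bullet(P)$ and $e,e'$ are primitive idempotents of degree $0$. The automorphism $a \mapsto v^{\deg a}a$ fixes $e$, so $M$ is isomorphic to the sum of the corresponding bimodules $Ae \otimes e'A$. Each summand contributes $\dim e'\Lambda e$ to both numbers.
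\end{proof}

\section{The Hecke category and its cells}
\label{sec:hecke}

\subsection{Notation}

Let $G$ be a complex connected reductive group with Weyl group $W$, chosen to have connected center and simply connected derived subgroup. Let $\mathbf{X}$ be its weight lattice, and $\mathfrak{R} \supset \mathfrak{R}^+$ its roots and positive roots. A prime is \emph{bad} if it divides a coefficient of the highest root of some simple factor, and \emph{good} otherwise.

The Hecke algebra $\bH$ over $\Z[v^{\pm1}]$ has standard basis $(H_w)$, normalized so that $b_s = H_s + v$ for a simple reflection $s$. Let $\tau: \bH \to \Z[v^{\pm1}]$ be the coefficient of $H_1$.

Let $\bk$ be an algebraically closed field of characteristic $p \ge 0$. If $p > 0$, let $\bO$ be its ring of Witt vectors, and let $\bK$ be an algebraic closure of the fraction field of $\bO$. For $E \in \{\bk,\bO,\bK\}$, let $(\sD^E,\star,\one)$ be the Hecke category of~\cite{ew} over $E$, or equivalently~\cite{rw}, the category of Borel-equivariant parity complexes on the flag variety of $G$. As a generator $P$ we take the sum of the Bott--Samelson objects for one reduced expression of each $w \in W$. We use the following facts from~\cite{ew, jw}.

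\begin{enumerate}
\item The category $\sD^E$ is Krull--Schmidt, its indecomposable objects are the shifts of objects $B_w^E$ indexed by $W$, and $K(\sD^E) = \bH$. Every object $X$ has a two-sided dual $X^\vee$.
\item Each $\Hom^\bullet(X,X')$ is free of finite rank for the right action of the ring $R = \End^\bullet(\one) = \Sym(E \otimes \mathbf{X})$, and its formation commutes with extension of scalars. Write $\oHom^\bullet$ for its quotient by the right action of the augmentation ideal of $R$. Over a field,
\begin{equation}\label{eqn:hom}
\sum_i \dim \oHom^i(X,\one)\, v^i = \tau([X]).
\end{equation}
\item Set $\pb_w = [B^\bk_w]$. If $p = 0$, then $\pb_w = b_w$. If $p>0$, then $\bk \otimes B_w^\bO \cong B_w^\bk$. The anti-involution $H_w \mapsto H_{w^{-1}}$ sends $\pb_w$ to $\pb_{w^{-1}}$. The structure constants of the basis $(\pb_w)$ lie in $\Z_{\ge0}[v^{\pm1}]$, and
\begin{equation}\label{eqn:base-change}
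\pb_w = \sum_{y \le w} m_{y,w} b_y \qquad\text{with $m_{y,w} \in \Z_{\ge0}[v^{\pm1}]$ and $m_{w,w} = 1$.}
\end{equation}
\end{enumerate}

\begin{lem}\label{lem:gldim}
Over $\bk$, the algebra $\oHom^\bullet(P,P)$ has finite global dimension.
\end{lem}
\begin{proof}
The double leaves of~\cite[\S6]{ew} form a cellular basis, with cells indexed by $W$. The algebra has $|W|$ simple modules, one for each $B_w$. It is therefore quasi-hereditary~\cite[Remark~3.10]{gl}.
\end{proof}

For $E = \bO$, twisted traces will be taken with coefficients in the discrete valuation ring $F = \bO[v^{\pm1}]_{(p)}$. This ring has residue field $\bk(v)$ and is contained in $\bK(v)$. In all three cases we write $\bH_E = F \otimes_{\Z[v^{\pm1}]} \bH$.

The algebra $\Q(v) \otimes \bH$ is split semisimple, and specialization at $v = 1$ identifies its simple modules with $\Irr(W)$. The central idempotent attached to $\chi \in \Irr(W)$ is
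\[
e_\chi = c_\chi^{-1} \sum_{w \in W} \chi(H_{w^{-1}}) H_w.
\]
Here the character values and the Schur element $c_\chi$ lie in $\Z[v^{\pm1}]$, and the lowest coefficient of $c_\chi$ is divisible only by bad primes~\cite[Chapter~4]{lus-book}, \cite[Chapters~7 and~9]{gp}. So if $p$ is good, each $c_\chi$ is a unit in $\bO[v^{\pm1}]_{(p)}$. It follows that
\begin{equation}\label{eqn:separable}
\text{for good $p$, $\bH_\bO = \prod_\chi \bH_\bO e_\chi$ is a product of matrix algebras.}
\end{equation}
Localizations of this kind were first used to study cells by Gyoja~\cite{gyoja} and Rouquier~\cite{rouquier}.

\subsection{Cells}

Write $y \le^p_{\mathrm{L}} w$ if $\pb_y$ occurs in $\pb_x\, \pb_w$ for some $x$, and define $\le^p_{\mathrm{R}}$ and $\le^p_\LR$ similarly. By positivity these are preorders. Their equivalence classes are the left, right, and two-sided $p$-cells. For $p = 0$ we recover the Kazhdan--Lusztig notions, and we omit the superscript on the preorders.

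A \emph{$p$-ideal} is a lower set $\Sigma \subset W$ for $\le^p_\LR$. The span $\pH_\Sigma$ of $\{\pb_w\}_{w \in \Sigma}$ is then a two-sided ideal of $\bH$. Let $\sD^\bk_\Sigma$ be the category of sums of shifts of the $B^\bk_w$ with $w \in \Sigma$.

Let $J$ be a two-sided $p$-cell, and choose a $p$-ideal $\Sigma \supset J$ such that $\Sigma \smallsetminus J$ is also a $p$-ideal. The bimodule $\pH_J = \pH_\Sigma/\pH_{\Sigma \smallsetminus J}$ does not depend on this choice. Specializing at $v=1$ and extending scalars to $\R$, we obtain a quotient $\sA_J$ of two ideals of $\R[W]$. Thus
\[
\sA_J \cong \prod_{\chi \in \Irr(J)} \End(\chi)
\]
for a subset $\Irr(J) \subset \Irr(W)$, and these subsets partition $\Irr(W)$. For a left $p$-cell $\Gamma \subset J$, let ${}^pV_\Gamma$ be the left cell module, a subquotient of $\pH_J$ with basis $\{\pb_w\}_{w \in \Gamma}$.

If $V$ is an $\bH$-module that is free of finite rank over $\Z[v^{\pm1}]$, then $\tr(h,V)$ and $[V:\chi]$ denote traces and multiplicities after specialization at $v = 1$.

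\subsection{Consequences of positivity}

The next lemma is essentially due to Kildetoft and Mazorchuk~\cite{km}. It holds for all $p \ge 0$.

\begin{lem}\label{lem:pf}
Let $J$ be a two-sided $p$-cell, and let $a = \sum_{w \in J} \pb_w \in \sA_J$.
\begin{enumerate}
\item There is a primitive idempotent $e \in \sA_J$, which is a limit of positive multiples of powers of $a$, all of whose coordinates are positive. Let $\chi_J$ be the simple module on which $e$ is nonzero.\label{it:pf-idem}
\item If $D \ne 0$ is an $\sA_J$-module with $\tr(\pb_w,D) \ge 0$ for all $w \in J$, then $[D:\chi_J] > 0$.\label{it:pf-trace}
\item If the $\pb_w$ act on an $\sA_J$-module $V \ne 0$ by nonnegative matrices, and all entries of the matrix of $a$ are positive, then $[V:\chi_J] = 1$. These assumptions hold for each left cell module in $J$.\label{it:pf-one}
\item As a left module, $\pH_J$ is the direct sum of the spans of the left $p$-cells in $J$. In other words, these cells are pairwise incomparable under $\le^p_{\mathrm{L}}$.\label{it:pf-sum}
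\end{enumerate}
\end{lem}
\begin{proof}
\eqref{it:pf-idem}~For $w \in J$, the set of basis elements occurring in $a\, \pb_w\, a$ spans an $\R[W]$-subbimodule of $\sA_J$, by positivity. This set is nonempty because $\sA_J$ has a unit, so it is all of $J$. Thus the operator $x \mapsto axa$ has a matrix with positive entries. By the Perron--Frobenius theorem, it has a simple eigenvalue that exceeds all others in absolute value, with a positive eigenvector.

Every two-sided ideal of $\R[W]$ is stable under $w \mapsto w^{-1}$, so $J = J^{-1}$ and $a$ is self-adjoint. The eigenvalues of $x \mapsto axa$ are the products of two eigenvalues of $a$ on the same simple module. Hence $a$ has exactly one eigenvalue $\lambda$ of maximal absolute value on $\bigoplus_{\chi \in \Irr(J)} \chi$, counted with multiplicity. Then $e = \lim (a/\lambda)^{2n}$ is a primitive idempotent. It has nonnegative coordinates and satisfies $aea = \lambda^2 e$, so its coordinates are positive.

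\eqref{it:pf-trace}~We have $[D:\chi_J] = \tr(e,D)$. The traces $\tr(\pb_w,D)$ do not all vanish, since the unit of $\sA_J$ has nonzero trace.

\eqref{it:pf-one}~By~\eqref{it:pf-trace}, $\chi_J$ occurs in $V$. So $\lambda$ is the Perron--Frobenius eigenvalue of $a$ on $V$, and it is simple. For a left cell module, the positivity of $a$ follows as in the first paragraph.

\eqref{it:pf-sum}~Let $\Omega \subset J$ span a left submodule. With respect to $J = \Omega \sqcup (J \smallsetminus \Omega)$, left multiplication by $e$ has a nonnegative matrix $\left(\begin{smallmatrix} e_{11} & e_{12} \\ 0 & e_{22}\end{smallmatrix}\right)$, whose diagonal entries are positive by~\eqref{it:pf-one}. From $e^2 = e$ we get $e_{11}e_{12}e_{22} = 0$, so $e_{12} = 0$. The same block then vanishes for each $\pb_w$ with $w \in J$, and hence for all of $\R[W]$. By positivity, it vanishes before specialization at $v = 1$ as well.
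\end{proof}

We call the representations $\chi_J$ \emph{$p$-special}. They are in bijection with the two-sided $p$-cells. The $0$-special representations are Lusztig's special representations~\cite{km, lus-special}; this will be needed only in Section~\ref{sec:bad}.

\begin{lem}\label{lem:cone}
Let $\chi$ be a simple $\R[W]$-module. Suppose that $\chi$ has a finite spanning set that lies in an open half-space and generates a cone stable under all $\pb_w$. Then $\chi$ is $p$-special. In particular, every $0$-special representation is $p$-special.
\end{lem}
\begin{proof}
Let $\chi \in \Irr(J)$. Some $\pb_w$ with $w \in J$ is nonzero on some vector $u$ of the spanning set. The cone contains no line, so $eu \ne 0$, and $\chi = \chi_J$.

For the last assertion, let $c$ be a two-sided $0$-cell, with idempotent $e$. Then $\chi_c \cong \sA_c e$ is spanned by the nonzero vectors $b_x e$ with $x \in c$. These have nonnegative coordinates. Their cone is stable under all $b_y$, and hence under all $\pb_w$ by~\eqref{eqn:base-change}.
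\end{proof}

\section{Two-sided cells}
\label{sec:two-sided}

For $Y \in \sD^E$ and a graded left $\sD^E$-module category $\sM$, write $\Tr(\sM,Y)$ for the twisted trace of $Y \star ({-})$. We set
\[
T_Y = \Tr(\sD^E,Y).
\]
By~\eqref{eqn:additive}, the rule $[m] \cdot [X] = [m \star \id_X]$ makes $T_Y$ a right $\bH_E$-module.

\begin{rmk}
If the grading is replaced by a Frobenius endomorphism, constructions of this kind recover the unipotent representations of finite reductive groups~\cite{lus-centre}. It is essential for us that $v$ is an indeterminate. For a small good prime, no specialization of $v^2$ in $\mathbb{F}_p^\times$ gives a semisimple Hecke algebra.
\end{rmk}

\begin{lem}\label{lem:finite}
The module $T_Y$ is unchanged if $\Hom^\bullet$ is replaced by $\oHom^\bullet$ in its definition. In particular, it is finitely generated over $F$. For $Y \in \sD^\bO$, we have
\[
T_{\bk \otimes Y} \cong \bk(v) \otimes_F T_Y \qquad\text{and}\qquad T_{\bK \otimes Y} \cong \bK(v) \otimes_F T_Y.
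\]
\end{lem}
\begin{proof}
Let $r \in R$ be homogeneous of positive degree. Taking $a = \id_Z \star r$ in~\eqref{eqn:cyclic} gives $(1 - v^{\deg r})[m \star r] = 0$. Since $1 - v^{\deg r}$ is a unit in $F$, we get $[m \star r] = 0$. The other assertions follow from the presentation in Lemma~\ref{lem:morita}\eqref{it:generator}.
\end{proof}

Now work over $\bk$, and assume that $\sM$ has finite-dimensional $\Hom^i$ spaces. Each homogeneous morphism $\nu: X \star Y \to X$ in $\sD^\bk$ determines a map
\[
\psi_\nu: \Tr(\sM,Y) \to F \otimes K(\sM), \qquad
[m: Z \to Y \star Z] \mapsto \ch\big((\nu \star \id_Z) \circ (\id_X \star m)\big).
\]
This is well defined by~\eqref{eqn:ch-cyclic}. For $[m] \in T_Y$ and $L \in \sM$, we have
\begin{equation}\label{eqn:psi-linear}
\psi_\nu([m \star \id_L]) = \psi_\nu([m]) \cdot [L].
\end{equation}
In particular, $\psi_\nu: T_Y \to \bH_\bk$ is a homomorphism of right modules.

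\begin{prop}\label{prop:embed}
Let $p \ge 0$ be arbitrary, let $\Sigma$ be a $p$-ideal, and let $Y \in \sD^\bk_\Sigma$. The maps $\psi_\nu: T_Y \to \bH_\bk$ take values in $F \otimes \pH_\Sigma$, and the intersection of their kernels is zero.
\end{prop}
\begin{proof}
The endomorphism that defines $\psi_\nu([m])$ factors through a shift of the object $X \star Y \star Z$ of $\sD_\Sigma^\bk$. So its generalized eigenobjects for nonzero eigenvalues lie in $\sD^\bk_\Sigma$. This proves the first claim.

Let $m: P \to Y \star P$ and $n: Y \star P \to P$ be homogeneous, and let $\epsilon: P^\vee \star P \to \one$ be the evaluation. By adjunction, there is a unique $\nu: P^\vee \star Y \to P^\vee$ with
\[
\epsilon \circ (\nu \star \id_P) = \epsilon \circ (\id_{P^\vee} \star n).
\]
Put $\varphi = (\nu \star \id_P) \circ (\id_{P^\vee} \star m)$. The adjunction isomorphism
\[
\oHom^\bullet(P,P) \xrightarrow{\sim} \oHom^\bullet(P^\vee \star P,\one), \qquad u \mapsto \epsilon \circ (\id \star u),
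\]
turns the operator $u \mapsto n \circ (\id_Y \star u) \circ m$ into precomposition with $\varphi$. Indeed,
\begin{align*}
\epsilon \circ (\id \star n) \circ (\id \star \id \star u) \circ (\id \star m)
&= \epsilon \circ (\nu \star u) \circ (\id \star m) \\
&= \epsilon \circ (\id \star u) \circ \varphi.
\end{align*}
Decomposing $P^\vee \star P$ into generalized eigenobjects and using~\eqref{eqn:hom}, we obtain
\[
\langle m,n \rangle = \tau(\ch \varphi) = \tau(\psi_\nu([m])).
\]
(Both sides vanish if $\deg \varphi \ne 0$.) By linearity, an element killed by all $\psi_\nu$ pairs to zero with all $n$. By Lemmas~\ref{lem:gldim} and~\ref{lem:finite}, Proposition~\ref{prop:nondeg} applies and shows that this element is zero.
\end{proof}

We can now compare ideals in characteristics $0$ and $p$.

\begin{prop}\label{prop:ideals}
Let $p$ be good. Every $p$-ideal $\Sigma$ is a $0$-ideal, and $\pH_\Sigma = {}^0\bH_\Sigma$.
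\end{prop}
\begin{proof}
Let $\Sigma'$ be the set of $y$ such that $m_{y,w} \ne 0$ for some $w \in \Sigma$. By positivity, $\Sigma'$ is a $0$-ideal. We have $\Sigma \subset \Sigma'$ and $\pH_\Sigma \subset {}^0\bH_{\Sigma'}$.

Let $\chi$ be such that $\pH_\Sigma\, e_\chi = 0$. We claim that $b_y e_\chi = 0$ for all $y \in \Sigma'$. Choose $w \in \Sigma$ with $m_{y,w} \ne 0$, and set
\[
X = B_w^\bO, \qquad Y = X \star X^\vee.
\]
By~\eqref{eqn:separable}, $e_\chi$ lies in $\bH_\bO$. Its image in $\bH_\bk$ kills $\bk(v) \otimes \pH_\Sigma$, so Proposition~\ref{prop:embed} gives $T_{\bk \otimes Y}\, e_\chi = 0$. By Lemma~\ref{lem:finite} and Nakayama's lemma, the direct summand $T_Y e_\chi$ of $T_Y$ is zero. Hence $T_{\bK \otimes Y}\, e_\chi = 0$.

Now work over $\bK$. Let $f$ be an idempotent endomorphism of $X$ whose image is a shift $B_y^\bK(i)$. Let $\eta: \one \to X^\vee \star X$ and $\nu: X \star X^\vee \to \one$ be the adjunction maps, and set $m = (\id_X \star \eta) \circ f: X \to Y \star X$. Then $(\nu \star \id_X) \circ m = f$, so $\psi_\nu([m]) = v^i b_y$. Since $[m]e_\chi = 0$, we get $b_y e_\chi = 0$, as claimed.

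The ideals $\pH_\Sigma$ and ${}^0\bH_{\Sigma'}$ therefore have the same span over $\Q(v)$. Comparing ranks gives $\Sigma = \Sigma'$. The ideals themselves are equal because~\eqref{eqn:base-change} is unitriangular.
\end{proof}

\begin{thm}\label{thm:two-sided}
If $p$ is good, then the two-sided $p$-cells of $W$ are its two-sided Kazhdan--Lusztig cells. For each such cell $J$, we have $\pH_J = {}^0\bH_J$.
\end{thm}
\begin{proof}
Write a two-sided $p$-cell $J$ as a difference of two $p$-ideals. By Proposition~\ref{prop:ideals}, $J$ is a union of two-sided $0$-cells $c$, and $\Irr(J)$ is the disjoint union of the sets $\Irr(c)$. Each $\Irr(c)$ contains a $p$-special representation, by Lemma~\ref{lem:cone}. Since $\Irr(J)$ contains only one, there is only one $c$. The second assertion follows from Proposition~\ref{prop:ideals}.
\end{proof}

\section{Left cells}
\label{sec:left}

Within $\pH_J$, the span of a left $p$-cell need not be spanned by Kazhdan--Lusztig basis elements (cf.~\cite{lm}). So Proposition~\ref{prop:ideals} has no one-sided analogue. Instead, we show that all left cell modules satisfy a common numerical identity, which prevents one of them from being a proper submodule of another.

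\subsection{A Lefschetz formula}

Assume that $p$ is zero or good, so that $\bH_\bk$ is split semisimple. For $Y \in \sD^\bk$, let $\kappa_\chi(Y)$ be the multiplicity in $T_Y$ of the simple right module labeled by $\chi$. Let $J$ be a two-sided $p$-cell, and let $\Sigma \supset J$ be such that $\Sigma$ and $\Sigma \smallsetminus J$ are $p$-ideals.

\begin{prop}\label{prop:lefschetz}
For every $Y \in \sD^\bk_\Sigma$ and every left $p$-cell $\Gamma \subset J$, we have
\[
\tr([Y], {}^pV_\Gamma) = \sum_{\chi \in \Irr(J)} [{}^pV_\Gamma : \chi]\, \kappa_\chi(Y).
\]
\end{prop}
\begin{proof}
We will show that both sides compute a twisted trace on the cell $2$-representation of $\Gamma$, whose construction we first recall. Consider the morphisms $f$ in $\sD^\bk_\Sigma$ such that no identity morphism of an object $B_x(i)$ with $x \in J$ factors through $\id_X \star f$, for any $X \in \sD^\bk$. Since the $B_x$ have local endomorphism rings, these morphisms form an ideal, stable under the left action of $\sD^\bk$. Let $\sM$ be the quotient category.

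The objects of $\sD^\bk_{\Sigma \smallsetminus J}$ vanish in $\sM$. So does the right action of the augmentation ideal of $R$, and hence the $\Hom^\bullet$ spaces of $\sM$ are finite-dimensional. By Lemma~\ref{lem:pf}\eqref{it:pf-sum}, if $x,y \in J$ lie in different left cells, then $X \star B_x$ and $X \star B_y$ have no common summand labeled by $J$, even up to shift. Thus $\sM = \bigoplus_\Gamma \sM_\Gamma$, where $K(\sM_\Gamma) = {}^pV_\Gamma$.

The action of $\sD^\bk$ on $\sM_\Gamma$ factors through the quotient by the $W$-invariants of positive degree in $R$. After forgetting the grading, this quotient is a fiat $2$-category. By construction, and because the radical of a graded algebra is graded, $\sM_\Gamma$ is a simple transitive $2$-representation with apex $J$. On such a $2$-representation, the objects in the apex act by projective bimodules~\cite[Theorem~11]{kmmz}. The objects of $\sD^\bk_{\Sigma \smallsetminus J}$ act by zero. Lemma~\ref{lem:projective} now gives
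\begin{equation}\label{eqn:dim-trace}
\dim \Tr(\sM_\Gamma,Y) = \tr([Y], {}^pV_\Gamma).
\end{equation}

Next, consider the map
\[
\alpha_\Gamma: T_Y \otimes_{\bH} {}^pV_\Gamma \to \Tr(\sM_\Gamma,Y), \qquad [m] \otimes [L] \mapsto [m \star \id_L].
\]
By Proposition~\ref{prop:embed}, finitely many maps $\psi_\nu$ embed $T_Y$ in a free $\bH_\bk$-module. This embedding splits, so it remains injective after tensoring with ${}^pV_\Gamma$. By~\eqref{eqn:psi-linear}, the resulting map factors through $\alpha_\Gamma$. Hence $\alpha_\Gamma$ is injective.

To show that it is bijective, we count dimensions. Let $e_J = \sum_{\chi \in \Irr(J)} e_\chi$, and let $e'$ be the unit of the ideal $F \otimes \pH_{\Sigma \smallsetminus J}$. The unit of $F \otimes \pH_\Sigma$ is $e_J + e'$. (For $p>0$, this uses~\eqref{eqn:separable} and the fact that cell ideals are saturated in $\bH_\bO$.) By Proposition~\ref{prop:embed}, $T_Y = T_Y e_J \oplus T_Y e'$. Lemma~\ref{lem:morita}\eqref{it:image} gives a surjection
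\[
T_Y \cong \Tr(\sD^\bk_\Sigma,Y) \to \Tr(\sM,Y) = \bigoplus_\Gamma \Tr(\sM_\Gamma,Y).
\]
It kills $T_Ye'$, which is spanned by classes $[m \star \id_X]$ with $X \in \sD^\bk_{\Sigma \smallsetminus J}$. Therefore
\[
\sum_\Gamma \dim \Tr(\sM_\Gamma,Y) \le \dim T_Y e_J = \dim (T_Y \otimes_\bH \pH_J) = \sum_\Gamma \dim (T_Y \otimes_\bH {}^pV_\Gamma).
\]
So every $\alpha_\Gamma$ is an isomorphism, and the proposition follows from~\eqref{eqn:dim-trace}.
\end{proof}

\begin{cor}\label{cor:flat}
Let $p$ be good, let $w \in J$, and let $\chi \in \Irr(J)$. Then $\kappa_\chi(\bk \otimes B_w^\bO) = \kappa_\chi(\bK \otimes B_w^\bO)$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:finite} and~\eqref{eqn:separable}, the first number is at least the second. By Proposition~\ref{prop:ideals} and Theorem~\ref{thm:two-sided}, we may apply Proposition~\ref{prop:lefschetz} over both $\bk$ and $\bK$, with the same $\Sigma$ and $J$. Summing over left cells, we find that $\sum_{\chi \in \Irr(J)} (\dim \chi)\kappa_\chi$ equals $\tr(\pb_w, \pH_J)$ in both cases.
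\end{proof}

\subsection{Comparison of left cells}

\begin{thm}\label{thm:left}
If $p$ is good, then the left (resp.~right) $p$-cells of $W$ are its left (resp.~right) Kazhdan--Lusztig cells. For each left cell $\Gamma$, the map
\[
{}^pV_\Gamma \to {}^0V_\Gamma, \qquad \pb_w \mapsto \sum_{y \in \Gamma} m_{y,w} b_y,
\]
is an isomorphism of $\bH$-modules.
\end{thm}
\begin{proof}
Fix a two-sided cell $J$. Let $\Omega \subset J$ be a nonempty subset that is both a union of left $p$-cells and a union of left $0$-cells, for example $\Omega = J$. We will find a left $p$-cell in $\Omega$ that is also a left $0$-cell. Removing it and repeating the argument shows that the two partitions of $J$ agree.

By Lemma~\ref{lem:pf}\eqref{it:pf-sum}, applied to both bases of $\pH_J = {}^0\bH_J$, the formula
\[
\theta_\Omega(\pb_x) = \sum_{y \in \Omega} m_{y,x} b_y \qquad (x \in \Omega)
\]
defines a homomorphism of left modules between the two spans of $\Omega$. It is unitriangular, and hence bijective.

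Choose $z \in \Omega$ of minimal length, so that $\theta_\Omega(\pb_z) = b_z$. Let $\Gamma'$ be the left $p$-cell of $z$, and $\Gamma$ its left $0$-cell. For $x \in \Gamma'$, the element $\pb_x$ occurs in some product $\pb_u\, \pb_z$. The image $\pb_u\, b_z$ of this product lies in the span of $\Gamma$. By positivity, so does $\theta_\Omega(\pb_x)$. Thus $\Gamma' \subset \Gamma$, and we have an exact sequence
\[
0 \to {}^pV_{\Gamma'} \xrightarrow{\theta_\Omega} {}^0V_\Gamma \to D \to 0,
\]
where $D$ is free over $\Z[v^{\pm1}]$ of rank $|\Gamma \smallsetminus \Gamma'|$.

Lemma~\ref{lem:pf}\eqref{it:pf-one}, for the $p$-canonical basis, applies to ${}^pV_{\Gamma'}$. It also applies to ${}^0V_\Gamma$, because $\sum_{w \in J} \pb_w - \sum_{w \in J} b_w$ is a nonnegative combination of the $b_y$. So $\chi_J$ occurs once in each, and $[D:\chi_J] = 0$. On the other hand, Proposition~\ref{prop:lefschetz} and Corollary~\ref{cor:flat} give
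\[
\tr(\pb_w, D) = \sum_{\chi \in \Irr(J)} [D:\chi]\, \kappa_\chi(B_w^\bk) \ge 0 \qquad\text{for all $w \in J$.}
\]
By Lemma~\ref{lem:pf}\eqref{it:pf-trace}, $D = 0$, and so $\Gamma' = \Gamma$.

The map in the statement is $\theta_\Gamma$. The assertion about right cells follows by applying $w \mapsto w^{-1}$.
\end{proof}

\section{The nilpotent cone}
\label{sec:nilpotent}

Proposition~\ref{prop:ideals} shows that $y \le_\LR w$ implies $y \le^p_\LR w$ when $p$ is good. In this section we prove the converse. We assume throughout that $p$ is zero or good.

\subsection{Singular supports}

Let $\mathcal{B}$ be the flag variety of the Langlands dual group of $G$, let $\cN$ be the nilpotent cone of that group, and let $\pi: T^*\mathcal{B} \to \cN$ be the moment map. Consider perverse sheaves on $\mathcal{B}$ with coefficients in $\bk$ that are constructible along the Bruhat cells. Let $w_0$ be the longest element of $W$. Write $\Delta_w$ and $\cL_w^\bk$ for the standard and simple objects attached to the cell labeled by $ww_0$, and set
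\[
Z^\bk(w) = \pi(\mathrm{SS}(\cL_w^\bk)),
\]
where $\mathrm{SS}$ denotes the singular support and we saturate the image under the action of the dual group. This is a closed union of nilpotent orbits. We need four known facts.

\begin{enumerate}
\item The multiplicity $[\Delta_y : \cL_w^\bk]$ is the coefficient of $y$ in $\pb_w|_{v=1}$. In good characteristic this is due to Achar--Riche~\cite[\S2]{ar}. Identify the Grothendieck group, for every $\bk$, with the dual of $\Z[W]$ in such a way that the basis $([\Delta_y])$ is dual to $(y)$. Then $([\cL_w^\bk])$ is dual to $(\pb_w|_{v=1})$.\label{it:dual-basis}
\item The characteristic cycle of a perverse sheaf is effective, and its support is the singular support. It depends only on the Euler characteristics of the stalks, and hence only on the class in the dual of $\Z[W]$; see~\cite[Chapters~IX and~X]{ks} and~\cite{vw}.\label{it:effective}
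\item For a closed union of orbits $Z \subset \cN$, the classes whose characteristic cycle is supported in $\pi^{-1}(Z)$ form a $W \times W$-submodule $U_Z$ of the dual of $\Z[W]$. This follows from Tanisaki's theorem that the characteristic cycle map to the top Borel--Moore homology of the Steinberg variety is equivariant~\cite{tanisaki}.\label{it:submodule}
\item In characteristic $0$, the set $Z^\bk(w)$ is the closure of a special nilpotent orbit~\cite{bv1,bb}. Moreover, $Z^\bk(w) \subset Z^\bk(y)$ if and only if $y \le_\LR w$; see~\cite[Proposition~3.23]{bv2} and~\cite{geck}.\label{it:char0}
\end{enumerate}

\begin{lem}\label{lem:monotone}
If $y \le^p_\LR w$, then $Z^\bk(w) \subset Z^\bk(y)$.
\end{lem}
\begin{proof}
Suppose that $\pb_y$ occurs in $\pb_x\, \pb_w\, \pb_{x'}$. By~\eqref{it:submodule}, the linear form $h \mapsto [\cL_y^\bk](\pb_x\, h\, \pb_{x'})$ lies in $U_{Z^\bk(y)}$. By~\eqref{it:dual-basis}, it is a nonnegative combination of classes of simple objects in which $[\cL_w^\bk]$ occurs. By~\eqref{it:effective}, their characteristic cycles cannot cancel, so $[\cL_w^\bk] \in U_{Z^\bk(y)}$.
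\end{proof}

\begin{thm}\label{thm:order}
Let $p$ be good.
\begin{enumerate}
\item We have $Z^\bk(w) = Z^\bK(w)$ for all $w \in W$. In particular, $Z^\bk(w)$ is the closure of a special nilpotent orbit.
\item The preorders $\le^p_\LR$ and $\le_\LR$ coincide. Every $0$-ideal $\Sigma$ is a $p$-ideal, and $\pH_\Sigma = {}^0\bH_\Sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
Dualizing~\eqref{eqn:base-change} gives
\[
[\cL_w^\bK] = \sum_x m_{w,x}(1)\, [\cL_x^\bk].
\]
So $Z^\bK(w)$ is the union of the sets $Z^\bk(x)$ with $m_{w,x} \ne 0$, one of which is $Z^\bk(w)$. If $m_{w,x} \ne 0$, then $w \le^p_\LR x$ by Proposition~\ref{prop:ideals}, and so $Z^\bk(x) \subset Z^\bk(w)$ by Lemma~\ref{lem:monotone}. This proves the first part.

If $y \le^p_\LR w$, then the first part and Lemma~\ref{lem:monotone} give $Z^\bK(w) \subset Z^\bK(y)$, so $y \le_\LR w$. The remaining assertions follow from Proposition~\ref{prop:ideals}.
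\end{proof}

\subsection{Affine Weyl groups}

The $p$-canonical basis of an affine Weyl group has the same positivity properties as above, and it contains the $p$-canonical basis of each standard parabolic subgroup.

\begin{cor}\label{cor:affine}
Let $p$ be good, and let $c$ be a two-sided Kazhdan--Lusztig cell of the affine Weyl group of $G$. There is an element $w \in c$ such that for every $x \le^p_\LR w$, the element $\pb_x$ lies in the span of $\{b_y \mid y \le_\LR w\}$.
\end{cor}
\begin{proof}
By~\cite[Theorem~4.8]{lus-cells}, $c$ contains an element $w$ of a finite standard parabolic subgroup. The prime $p$ is good for that subgroup, so Theorem~\ref{thm:order} gives the claim for $x = w$. The span in question is a two-sided ideal, so the general case follows by positivity.
\end{proof}

\section{Bad primes}
\label{sec:bad}

In this section, $p > 0$ is arbitrary. We construct $p$-special representations by localizing Soergel bimodules at a point of the Cartan subalgebra in characteristic $p$. For localization to reflection subgroups, and its relation to Smith theory and to work of Hazi, see~\cite{w-refl}.

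Let $\xi: \mathbf{X} \to \bk$ be an additive map. Let $\mathfrak{R}_\xi$ be the root system consisting of the roots killed by $\xi$, and let $W_\xi$ be its Weyl group. Let $\delta_\xi \in \Sym(\R \otimes \mathbf{X})$ be the product of the positive roots in $\mathfrak{R}_\xi$. The $W$-translates of $\delta_\xi$ span an irreducible representation $\chi_\xi$, the \emph{Macdonald representation} of $\mathfrak{R}_\xi$~\cite{macdonald}.

\begin{prop}\label{prop:macdonald}
The representation $\chi_\xi$ is $p$-special.
\end{prop}
\begin{proof}
Let $W^\xi$ be the set of $x \in W$ that send the positive roots of $\mathfrak{R}_\xi$ to positive roots. The module $V = \Z[W] \otimes_{\Z[W_\xi]} \sgn$ has a basis $u_x = x \otimes 1$ indexed by $W^\xi$. For a simple reflection $s$ with root $\alpha_s$, we have
\begin{equation}\label{eqn:induced}
b_s u_x = \begin{cases} 0 & \text{if $x^{-1}\alpha_s \in \mathfrak{R}_\xi$,} \\ u_x + u_{sx} & \text{otherwise.} \end{cases}
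\end{equation}
The map $u_x \mapsto x\delta_\xi$ is $W$-equivariant. Each $x\delta_\xi$ is a product of positive roots, so it is positive on the dominant chamber. By Lemma~\ref{lem:cone}, it is enough to show that each $\pb_w$ acts on $V$ by a nonnegative matrix.

Let $R = \Sym(\bO \otimes \mathbf{X})$, and let $S$ be its localization at the kernel of the map $R \to \bk$ given by $\xi$. Equivariant cohomology is a monoidal functor from $\sD^\bO$ to $R$-bimodules, which sends $B_s$ to $R \otimes_{R^s} R$; we ignore gradings. So $\sD^\bO$ acts on $(R,S)$-bimodules. Let $S_x$ be the bimodule $S$ on which $r \in R$ acts by $x^{-1}(r)$. For an $(R,S)$-bimodule $N$ that is finitely generated over $S$, let $\rho_y(N)$ be the rank of the pairing
\[
\Hom(N,S_y) \times \Hom(S_y,N) \to \End(S_y) = S \to \bk.
\]
This number is nonnegative and additive in $N$, and $\rho_y(S_x) = \delta_{x,y}$. We claim that for $X \in \sD^\bO$ and $x,y \in W^\xi$, the coefficient of $u_y$ in $[X]u_x$ is $\rho_y(X \star S_x)$. This will finish the proof.

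Both sides are additive, so we may assume that $X = X' \star B_s$ is a Bott--Samelson object, and use induction on its length. Put $\beta = x^{-1}\alpha_s$. The natural map $B_s \star S_x \to S_x \oplus S_{sx}$ has determinant $\pm\beta$ over $S$. If $\beta \notin \mathfrak{R}_\xi$, it is an isomorphism, in agreement with~\eqref{eqn:induced}.

Suppose that $\beta \in \mathfrak{R}_\xi$, and let $t$ be the corresponding reflection. We must show that $\rho_y(X \star S_x) = 0$. The bimodule $X \star S_x$ is the localization of $N \otimes_{R^t} R$ for some $R$-bimodule $N$, and $S_y$ is the localization of the twisted bimodule $R_y$. The extension $R^t \subset R$ is Frobenius, with dual bases $(r_i)$, $(r'_i)$ satisfying $\sum r_i r'_i = \beta$. By adjunction, any bimodule maps $f: R_y \to N \otimes_{R^t} R$ and $g: N \otimes_{R^t} R \to R_y$ have the form
\[
f(1) = \sum f_0(r_i) \otimes r'_i, \qquad g(n \otimes r) = g_0(n) r,
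\]
with $f_0$ and $g_0$ left $R$-linear. The map $g_0f_0$ is multiplication by some $c \in R$, so $gf(1) = c\beta$. This element is killed by $\xi$, as required.
\end{proof}

\begin{thm}\label{thm:bad}
If $p$ is bad, then $W$ has more two-sided $p$-cells than two-sided Kazhdan--Lusztig cells. The two partitions into left cells, and into right cells, are also different.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:cone} and Proposition~\ref{prop:macdonald}, the first claim holds as soon as some $\chi_\xi$ is not special in Lusztig's sense. Choose a simple root whose coefficient in the highest root of its simple factor is $p$. Since $G$ has connected center, there is a $\xi$ that is $1$ on this root and $0$ on the other simple roots. In this simple factor, $\mathfrak{R}_\xi$ is obtained by deleting the chosen node from the extended Dynkin diagram. The other factors contribute sign representations to $\chi_\xi$, so we may assume that $\mathfrak{R}$ is irreducible.

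In types $B_n$, $C_n$, and $D_n$, we have $p = 2$, and we can take $\mathfrak{R}_\xi$ of type $D_n$, $C_1 \times C_{n-1}$, and $D_2 \times D_{n-2}$, respectively. Then $\chi_\xi$ is labeled by the pair of partitions $((1^n),\varnothing)$, $(\varnothing,(2,1^{n-2}))$, or $\{(2,2,1^{n-4}),\varnothing\}$. None of these is special~\cite[Chapter~4]{lus-book}.

In the exceptional types, we choose $\mathfrak{R}_\xi$ as follows.
\[
\begin{array}{c|ccccc}
 & G_2 & F_4 & E_6 & E_7 & E_8 \\ \hline
p = 2 & A_1 \times A_1 & B_4 & A_5 \times A_1 & A_7 & D_8 \\
p = 3 & A_2 & A_2 \times A_2 & A_2 \times A_2 \times A_2 & A_5 \times A_2 & E_6 \times A_2 \\
p = 5 & & & & & A_4 \times A_4
\end{array}
\]
The lowest degree in which $\chi_\xi$ occurs in the symmetric algebra is the number of positive roots of $\mathfrak{R}_\xi$. These numbers are $2, 16, 16, 28, 56$ in the first row and $3, 6, 9, 18, 39$ in the second. By the tables in~\cite[Chapter~4]{lus-book} or~\cite[Appendix~C]{gp}, none is the lowest degree of a special representation of the group in question. In the last row, $\chi_\xi$ is the representation $420_y$, which belongs to the family of the special representation $4480_y$.

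Finally, Lemma~\ref{lem:pf}\eqref{it:pf-sum} shows that two-sided equivalence is generated by left and right equivalence. Inversion exchanges left and right cells. So if the left cells or the right cells agreed, the two-sided cells would agree too.
\end{proof}

\end{document}
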